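\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\p}{\partial}
\newcommand{\q}{\mathfrak q}

\begin{document}

\title[Stable blow-up in the energy space]{Stable blow-up in the energy space for critical Yang--Mills fields and 2-equivariant wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equivariant Yang--Mills equation on $\R^{1+4}$ and $2$-equivariant wave maps $\R^{1+2}\to\mathbb S^2$. Both have a blow-up regime known to be stable in a norm one derivative stronger than the energy norm. We prove that every finite energy solution which blows up by concentrating one soliton is stable in the energy norm itself: all nearby data blow up with one bubble at a nearby time. Every such solution concentrates at the rate $(T-t)^{1+o(1)}$. We also show that all non-stationary solutions near the soliton blow up in at least one time direction, and that an open dense set of data of arbitrary energy either scatter or blow up with one bubble. The proofs rest on a Riccati inequality for a logarithmically corrected modulation parameter.
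\end{abstract}

\maketitle

\section{Introduction}

\subsection{Yang--Mills fields and wave maps}

We consider two energy critical geometric wave equations. The first is the $SO(4)$ Yang--Mills system on $\R^{1+4}$, for connections of the form $A^{ij}_\alpha=(\de^i_\alpha x^j-\de^j_\alpha x^i)r^{-2}(1-\psi(t,r))$. The second is the wave map equation from $\R^{1+2}$ to $\mathbb S^2$, for maps of the form $(\sin\psi(t,r)\cos k\theta,\sin\psi(t,r)\sin k\theta,\cos\psi(t,r))$ with $k=2$. Both reduce to
\begin{equation}\label{eq}
\p_t^2\psi-\p_r^2\psi-\frac1r\p_r\psi+\frac{f(\psi)}{r^2}=0,\qquad f=GG',
\end{equation}
where
\[
G(\psi)=1-\psi^2\quad\text{(YM)},\qquad\qquad G(\psi)=2\sin\psi\quad\text{(WM)}.
\]
All our statements concern both cases. We write $\vec\psi=(\psi,\p_t\psi)$, take data at $t=0$, and denote the maximal interval of existence by $(T_-,T_+)$. Set
\[
\E(\vec\psi;\rho):=\int_0^\rho\Big((\p_t\psi)^2+(\p_r\psi)^2+\frac{G(\psi)^2}{r^2}\Big)r\,dr .
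\]
The energy $\E(\vec\psi):=\E(\vec\psi;\infty)$ is conserved, and it is invariant under the scaling $\psi(t,r)\mapsto\psi(t/\la,r/\la)$.

If $(\psi_0,\psi_1)$ has finite energy, then $\psi_0$ has limits $i$ at $r=0$ and $j$ at $r=\infty$, both zeros of $G$. The pairs with given limits form an affine space $\HH_{i,j}$, on which distances are measured by
\[
\|(g,p)\|_{\HH}^2:=\|g\|_H^2+\int_0^\infty p^2\,r\,dr,\qquad \|g\|_H^2:=\int_0^\infty\Big((\p_rg)^2+\frac{g^2}{r^2}\Big)r\,dr .
\]
The \emph{energy space} $\HH$ is the disjoint union of these classes. A solution in $\HH_{j,j}$ \emph{scatters} if $T_+=\infty$ and $\|\vec\psi(t)-(j,0)-\vec\varphi_L(t)\|_{\HH}\to0$ as $t\to\infty$, where $\varphi_L$ is a finite energy solution of
\begin{equation}\label{free}
\p_t^2\varphi-\p_r^2\varphi-\frac1r\p_r\varphi+\frac4{r^2}\varphi=0 .
\end{equation}

Up to the symmetries $\psi\mapsto-\psi$ and, for (WM), $\psi\mapsto\psi+\pi$, the nonconstant stationary solutions of finite energy (the \emph{solitons}) are the functions $Q_\la(r)=Q(r/\la)$, where
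\[
Q(r)=\frac{r^2-1}{r^2+1}\quad\text{(YM)},\qquad\qquad Q(r)=2\arctan r^2\quad\text{(WM)} .
\]
The pairs $\vec Q_\la=(Q_\la,0)$ are the minimizers of the energy in their class, which we call $\HH_Q$.

\subsection{History and motivation}

Struwe \cite{Str} showed that a singularity of an equivariant wave map forms by concentration of a harmonic map. The following stronger statement is due to Jia and Kenig. For wave maps it is now known continuously in time \cite{JL2}.

\begin{thm}[{\cite[Theorem 1.2]{JiaK}}]\label{t:JK}
Let $\vec\psi(t)\in\HH_{i,j}$ solve \eqref{eq}. There exist times $t_n\uparrow T_+$, an integer $J\ge0$, solitons $Q^1,\dots,Q^J$ with $Q^1(0)=i$ and $Q^{l+1}(0)=Q^l(\infty)$, and scales $\la_{n,1}\ll\dots\ll\la_{n,J}\ll\la_{n,J+1}$, such that
\[
\vec\psi(t_n)=\sum_{l=1}^J\big(Q^l(\cdot/\la_{n,l})-Q^l(\infty),0\big)+\vec\psi_n^*+o_{\HH}(1).
\]
If $T_+<\infty$, then $J\geq1$, $\la_{n,J+1}=T_+-t_n$, and $\vec\psi_n^*=\vec\psi^*$ is a fixed finite energy pair with $\psi^*(0)=Q^J(\infty)$. If $T_+=\infty$, then $\la_{n,J+1}=t_n$ and $\vec\psi^*_n=(j,0)+\vec\varphi_L(t_n)$, where $\varphi_L$ solves \eqref{free}, and $Q^J(\infty)=j$ when $J\ge1$.
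\end{thm}

When $T_+<\infty$, the energy inside the backward light cone is nonincreasing, so the theorem gives
\begin{equation}\label{conc}
\lim_{t\to T_+}\E(\vec\psi(t);T_+-t)=J\,\E(\vec Q),\qquad J\ge1 .
\end{equation}
We say that the solution \emph{blows up with one bubble} if $J=1$ in \eqref{conc}.

The instability of the soliton was proved by C\^ote \cite{Cote}, and the collapse of the Yang--Mills instanton was predicted in \cite{BOS}. Rodnianski and Sterbenz \cite{RS} constructed stable blow-up for wave maps with $k\ge4$. Rapha\"el and Rodnianski treated all $k\geq1$ and the Yang--Mills equation. In our two cases their result reads as follows.

\begin{thm}[\cite{RR}]\label{t:RR}
There is a nonempty set of data, open in a norm with one more derivative than the energy norm, for which the solution of \eqref{eq} blows up with one bubble at the scale $\la(t)=(c+o(1))(T_+-t)|\log(T_+-t)|^{-1/2}$.
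\end{thm}

Many other regimes exist. Krieger, Schlag and Tataru found the rates $(T_+-t)|\log(T_+-t)|^{-\nu}$, $\nu>3/2$, for (YM) \cite{KST2}, and a continuum of polynomial rates for wave maps with $k=1$ \cite{KST1}. Some of the latter are stable under sufficiently regular perturbations \cite{KMS}. For (WM), finite time blow-up with two bubbles was constructed by Jendrej and Krieger \cite{JKr}, and with any number of bubbles by Krieger and Palacios \cite{KP}. Jendrej, Yin and Zhao \cite{JYZ} recently proved that for wave maps with $k\geq2$ the radiation $\vec\psi^*$ cannot be smooth.

These works leave open whether singularity formation is stable in the energy space, where the Cauchy problem is naturally posed. For the mass critical Schr\"odinger equation, stability of blow-up in the energy space goes back to Merle and Rapha\"el \cite{MR,Ra}. For \eqref{eq} we know of no earlier example of an open subset of $\HH$ consisting of blow-up data. The obstacle is that the speed $\la'(t)$ tends to zero in Theorem \ref{t:RR}. A perturbation of any fixed size in $\HH$ eventually carries more energy than the motion of the bubble, and it may be concentrated at any scale. One could therefore expect it to halt the collapse.

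\subsection{Main results}

Our first result says that this never happens. Let $\B\subset\HH$ be the set of data whose solution blows up with one bubble in forward time. For such a solution and $t$ near $T_+$, let $\la_*(t)$ be the smallest $r$ with $|\psi(t,r)-\psi(t,0)|=Q(1)-Q(0)$. This is the scale of the bubble.

\begin{thm}[Main Theorem 1]\label{t:1}
The set $\B$ is open in $\HH$, and $T_+$ is continuous on $\B$. Every solution with data in $\B$ satisfies
\[
\lim_{t\to T_+}\frac{\log\la_*(t)}{\log(T_+-t)}=1 .
\]
\end{thm}

No smallness or additional regularity is assumed. In particular, the singularities of \cite{RR} and \cite{KST2} survive all small finite energy perturbations. The second statement shows that the polynomial rates of \cite{KST1} have no counterpart for one-bubble solutions of \eqref{eq}.

Near the soliton we can say which data blow up.

\begin{thm}[Main Theorem 2]\label{t:2}
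There exist $\e_0,C_0>0$ such that the following holds for $(\psi_0,\psi_1)\in\HH_Q$ with $0<\E(\psi_0,\psi_1)-\E(\vec Q)<\e_0^2$.
\begin{enumerate}
\item[(a)] At least one of $T_-$, $T_+$ is finite. If $\psi_1=0$, then both are finite.
\item[(b)] The function $T_+$, with values in $(0,\infty]$, is continuous at $(\psi_0,\psi_1)$.
\item[(c)] Let $\la$ be the scale of $\psi_0$ given by Lemma \ref{l:mod}, and let $b:=\la^{-1}\int_0^\infty\psi_1\,(r\p_rQ_\la)\,r\,dr$. If $b\ge C_0(\E(\psi_0,\psi_1)-\E(\vec Q))$, then $T_+\le C_0\la/b$.
\end{enumerate}
\end{thm}

For example, by (c), all data within distance $c\,b_0$ of $(Q,b_0\,r\p_rQ)$ blow up in time $O(1/b_0)$, if $c$ and $b_0>0$ are small. Our last result identifies the generic behavior at all energies.

\begin{thm}[Main Theorem 3]\label{t:3}
Any finite energy data whose solution does not scatter can be moved into $\B$ by adding a pair of functions in $C_c^\infty(0,\infty)$ of arbitrarily small $\HH$ norm. Consequently, the data which scatter or blow up with one bubble form an open dense subset of $\HH$. If $i\ne j$, an open dense set of data in $\HH_{i,j}$ blows up with one bubble in both time directions.
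\end{thm}

Thus the bubble trees of \cite{JKr,KP}, and all forward global solutions which do not scatter, lie in a closed nowhere dense set. All perturbations in this paper preserve the symmetry reduction \eqref{eq}. We make no claim for wave maps with $k\neq2$, nor about the stability of the logarithmic factor in Theorem \ref{t:RR}.

\subsection{Outline}

Our starting point is the modulation method of Rodriguez \cite{Rod} for threshold wave maps with $k=1$. There the zero mode $\La Q=r\p_rQ$ fails logarithmically to lie in $L^2$. Rodriguez cuts it off at a time-dependent radius, corrects the scale by the truncated pairing, and adds a localized virial term. The result is an approximate velocity whose derivative has a sign. The virial correction comes from Jendrej \cite{J} and Jendrej and Lawrie \cite{JL1}, and has its origin in \cite{RSz}.

For \eqref{eq} the same logarithmic divergence occurs one derivative lower. Here $\La Q\sim r^{-2}$ lies in $L^2(r\,dr)$, but its pairing with $g\in H$ can diverge. Writing $\psi=Q_\la+g$, we correct the quantity $Y=\la^{-2}\int\La Q_\la\,\p_t\psi\,r\,dr$ by virial terms and by a truncated pairing. We obtain a functional $Z$ with
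\[
Z'\ge cZ^2+cD,
\]
where $D$ is a positive definite weighted norm, squared, of $(g,\p_t\psi)$. This is Proposition \ref{p:main}.

In \cite{Rod} the threshold condition bounds the radiation by the interaction of the bubbles, so errors of size $o(1)\|g\|_H^2$ are acceptable. We have no such bound, and every error must be small relative to $D$. Two devices achieve this. First, the virial terms are built from a primitive of $\La Q_\la\,\p_t\psi$, so that neither $D$ nor the errors contain derivatives of $g$. Their sign comes from the Bogomol'nyi factorization, and is a lower order form of the repulsivity used in \cite{RS,RR}. Second, we truncate the pairing at the radius $1/|Y|$ and also in amplitude. The amplitude cutoff is active only when $Y^2\ll D$, where it costs nothing.

Section 4 deduces Theorems \ref{t:1} and \ref{t:2}. The Riccati inequality also limits the radiation which a bubble can meet without collapsing. In Section 5 we violate that limit with a thin incoming pulse, which proves Theorem \ref{t:3}.

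\section{Preliminaries}

We write $\La=r\p_r$. \emph{An integral written without a differential is taken with respect to $dr/r$}, over $(0,\infty)$ unless limits are shown. We set $\|u\|^2=\int u^2$, and a subscript on a norm restricts its domain. Thus $\|(g,p)\|_\HH^2=\|\La g\|^2+\|g\|^2+\|rp\|^2$, and $\|g\|_{L^\infty}\lesssim\|g\|_H$. Young's inequality in the variable $\log r$ gives Hardy's inequalities
\begin{equation}\label{hardy}
\Big\|r^{\alpha}\int_r^\infty|u|\Big\|\le\frac1\alpha\|r^\alpha u\|,\qquad
\Big\|r^{-\alpha}\int_0^r|u|\Big\|\le\frac1\alpha\|r^{-\alpha}u\|\qquad(\alpha>0).
\end{equation}
We fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(0,1]$ and $\chi=1$ on $[2,\infty)$.

\subsection{Cauchy theory}

We use the following standard facts; see \cite{STZ}, \cite{CKM} and the appendix of \cite{JiaK}.

\begin{prop}\label{p:cauchy}
\begin{enumerate}
\item[(i)] Data in $\HH_{i,j}$ have a unique maximal solution $\vec\psi\in C((T_-,T_+);\HH_{i,j})$. If $0\in I\Subset(T_-,T_+)$, then nearby data have solutions on $I$, which depend continuously on the data, uniformly on $I$.
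\item[(ii)] Solutions which agree on $\{r\le\rho\}$ at time $t_0$ agree on $\{r\le\rho-|t-t_0|\}$ while both exist.
\item[(iii)] Suppose the data are smooth, equal to $(i,0)$ near $r=0$, and equal to $(j,0)$ for large $r$. Then $r^{-2}(\psi-i)$ is a smooth radial function on $(T_-,T_+)\times\R^6$, and $\psi(t,r)=j$ for large $r$. Such data are dense in $\HH_{i,j}$.
\item[(iv)] The set of data which scatter is open. If $J=0$ in Theorem \ref{t:JK}, the solution scatters.
\end{enumerate}
\end{prop}

We also recall that finite energy solutions of \eqref{free} satisfy $\|\vec\varphi_L(t)\|_{\HH(r\le t/2)}\to0$ as $t\to\infty$. This follows by density from the interior decay of the free wave $r^{-2}\varphi_L$ on $\R^{1+6}$.

\subsection{Maps near the soliton}

Define functions of $y>0$ by
\[
\phi:=\La Q=G(Q),\qquad\ka:=G'(Q),\qquad\mu:=-G''(Q),\qquad\om:=y^2\phi .
\]
Explicitly,
\[
\begin{array}{llll}
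\text{(YM)}&\phi=\dfrac{4y^2}{(1+y^2)^2},&\ka=2\dfrac{1-y^2}{1+y^2},&\mu=2,\\[3mm]
\text{(WM)}&\phi=\dfrac{4y^2}{1+y^4},&\ka=2\dfrac{1-y^4}{1+y^4},&\mu=\phi .
\end{array}
\]
As $y\to0$ we have $\phi=4y^2+O(y^4)$ and $\ka=2+O(y^2)$. As $y\to\infty$ we have $\om=4+O(y^{-2})$ and $\ka=-2+O(y^{-2})$. The chain rule gives
\begin{equation}\label{ids}
\begin{gathered}
\La\phi=\ka\phi,\qquad\La\om=(2+\ka)\om,\qquad\La\ka=-\mu\phi,\\
\La^2-f'(Q)=(\La+\ka)(\La-\ka),\qquad f''(Q)=-(\La\mu+3\ka\mu).
\end{gathered}
\end{equation}
For $(\psi_0,\psi_1)\in\HH_Q$, completing the square gives the Bogomol'nyi identity
\begin{equation}\label{bog}
\E(\psi_0,\psi_1)=\E(\vec Q)+\|r\psi_1\|^2+\|\La\psi_0-G(\psi_0)\|^2 .
\end{equation}
The set
\[
\U(\e):=\{\vec\psi\in\HH_Q:\ \E(\vec\psi)<\E(\vec Q)+\e^2\}
\]
is open and invariant under the flow. The next lemma is a standard form of orbital stability (compare \cite{Cote,RS}).

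\begin{lem}\label{l:mod}
There is $c_1>0$ such that the following holds for small $\e$. For each $(\psi_0,\psi_1)\in\U(\e)$ there is a unique $\la>0$ for which $g:=\psi_0-Q_\la$ satisfies $\|g\|_H\le c_1$ and
\begin{equation}\label{orth}
\int\frac{\La\chi}{\phi}\Big(\frac r\la\Big)\,g=0 .
\end{equation}
Moreover $\|(g,\psi_1)\|_\HH\lesssim\e$. The parameter $\la$ is continuous on $\U(\e)$, and is $C^1$ in time along solutions.
\end{lem}

\begin{proof}
After rescaling, $\psi_0(1)=Q(1)$. Set $g_0=\psi_0-Q$ and $w=\La\psi_0-G(\psi_0)$, so that $\|w\|\le\e$. Since $G''$ is bounded, $(\La-\ka)g_0=w+O(g_0^2)$. Hence
\[
g_0(r)=\phi(r)\int_1^r\phi^{-1}\big(w+O(g_0^2)\big).
\]
For $r'$ between $1$ and $r$ we have $\phi(r)/\phi(r')\lesssim\min(r/r',r'/r)^2$. Therefore the norm $n(\rho)$ of $g_0$ in $L^2(dr/r)\cap L^\infty$ on $[1/\rho,\rho]$ satisfies $n(\rho)\lesssim\e+n(\rho)^2$. As $n(1)=0$, continuity gives $n(\rho)\lesssim\e$ for all $\rho$. The equation for $g_0$ then gives $\|g_0\|_H\lesssim\e$.

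The derivative of the left side of \eqref{orth} with respect to $\log\la$ is $1+O(\|g\|_H)$. The implicit function theorem gives a locally unique solution with $|\log\la|\lesssim\e$, and its regularity. Any $\la$ with $\|g\|_H\le c_1$ is close to $1$, so uniqueness follows.
\end{proof}

\section{The modulation method near one bubble}

In this section $\e$ is small, and $\vec\psi(t)\in\U(\e)$ is a solution with modulation parameter $\la(t)$. Implied constants do not depend on $\e$. We set
\[
g:=\psi-Q_\la,\qquad p:=\p_t\psi,\qquad\ell:=\la'/\la,\qquad y:=r/\la .
\]
The functions $Q,\phi,\ka,\mu,\om,\chi$ and all weights are evaluated at $y$ unless another argument is shown. The time derivative of such a weight $a$ is $-\ell\La a$. By \eqref{ids},
\begin{equation}\label{geq}
\p_tg=p+\ell\phi,\qquad r^2\p_tp=(\La+\ka)(\La-\ka)g-R,
\end{equation}
where $R:=f(Q+g)-f(Q)-f'(Q)g=\frac12f''(Q)g^2+O(|g|^3)$.

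Until the end of the proof of Proposition \ref{p:main}, we take the solution to be of the kind in Proposition \ref{p:cauchy}(iii). This justifies the differentiations and integrations by parts below.

\subsection{Modulation equations}

Define
\[
P(r):=\int_0^r\om p,\qquad Y:=P(\infty)=\la^{-2}\int_0^\infty\phi\,p\,r\,dr,
\]
and
\[
D_0:=\|P/y\|^2,\qquad D:=Y^2+\|P/y\|^2+\|P/y^2\|^2+\la^{-2}\int\phi g^2 .
\]
Note that $\La P=\om p$, and that $D=0$ only if $\vec\psi=\vec Q_\la$. The Cauchy--Schwarz inequality and \eqref{hardy} give
\begin{equation}\label{basic}
|P|\lesssim\frac\e\la\min(y^3,1),\qquad D\lesssim\frac{\e^2}{\la^2},\qquad\|r(P-Y)\|\lesssim\e .
\end{equation}
The asymptotics of $\phi$ give
\begin{equation}\label{gD}
\|yg/\la\|_{y\le4}+\|g/r\|_{y\ge1}\lesssim D^{1/2}.
\end{equation}

We call a smooth weight $a(y)$ \emph{admissible} if $a$ and $\La a$ are bounded, and $|a-a_\infty|+|\La a|\lesssim y^{-2}$ for $y\geq 1$, for some constant $a_\infty$. Implied constants may depend on these bounds. The weight $\mu$ is admissible, with $\mu_\infty=2$ for (YM) and $\mu_\infty=0$ for (WM).

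\begin{lem}\label{l:eqs}
We have
\begin{equation}\label{ell}
|\ell|\lesssim D_0^{1/2},\qquad|\la'|\lesssim\e,\qquad|Y'|\lesssim D,
\end{equation}
and
\begin{equation}\label{Y'}
Y'=\frac1{2\la^2}\int(\La\mu+3\ka\mu)\phi g^2-\ell\int\mu\phi P+O(\e D).
\end{equation}
Moreover,
\begin{equation}\label{Pt}
\p_tP=\la^{-2}\phi(\La-\ka)g+S,
\end{equation}
where, for every admissible $a$,
\begin{equation}\label{Sest}
\la\|S/y\|_{y\le4}\lesssim\e D^{1/2},\qquad\int|g|\,|aS-a_\infty\chi Y'|\lesssim\e D .
\end{equation}
\end{lem}

\begin{proof}
Let $z=\La\chi/\phi$, which is supported in $[1,2]$. Differentiating \eqref{orth} gives
\[
(1+O(\e))\,\ell=-\int zp=\int\La(z/\om)\,P .
\]
The last integral is $O(D_0^{1/2})$. Together with \eqref{basic}, this proves the first two bounds in \eqref{ell}.

Next we differentiate $P$, using \eqref{geq} and the identities $\om/r^2=\phi/\la^2$ and $\phi(\La+\ka)u=\La(\phi u)$. This gives \eqref{Pt} with
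\[
S=-\la^{-2}\int_0^r\phi R-\ell\int_0^r(2+\ka)\La P
=-\la^{-2}\int_0^r\phi R-\ell(2+\ka)P-\ell\int_0^r\mu\phi P .
\]
Letting $r\to\infty$, we obtain $Y'=S(\infty)=-\la^{-2}\int\phi R-\ell\int\mu\phi P$. Since $\int\phi|P|\lesssim D_0^{1/2}$, we have $|Y'|\lesssim D$ and $|S|\lesssim D+|\ell||P|$. The formula for $f''(Q)$ in \eqref{ids} gives \eqref{Y'}.

By \eqref{hardy}, \eqref{gD} and \eqref{ell},
\[
\la\|S/y\|_{y\le4}\lesssim\|yg^2/\la\|_{y\le4}+|\la'|\,\|P/y\|\lesssim\e D^{1/2}.
\]
Together with \eqref{gD} and $|Y'|\lesssim D$, this also bounds the part $y\le2$ of the integral in \eqref{Sest}.

For $y\geq2$ we write $aS-a_\infty Y'=(a-a_\infty)S+a_\infty(S-Y')$. The first term contributes at most
\[
C\int_{y\ge2}|g|\,y^{-2}(D+|\ell||P|)\lesssim\e D .
\]
For the second term we have
\[
S-Y'=\la^{-2}\int_r^\infty\phi R-\ell(2+\ka)P+\ell\int_r^\infty\mu\phi P .
\]
The last two summands have norm $O(|\ell|\,\|P/y\|)=O(D)$ on $\{y\geq2\}$, by \eqref{hardy}. Their pairing with $|g|$ is thus $O(\e D)$. Finally, $\la^{-2}\phi\lesssim r^{-2}$, so \eqref{hardy} and \eqref{gD} give
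\[
\int_{y\ge2}|g|\,\la^{-2}\int_r^\infty\phi|R|\lesssim\|g/r\|_{y\ge2}\,\Big\|r\int_r^\infty\frac{g^2}{r^2}\Big\|_{y\geq2}\lesssim D^{1/2}\|g^2/r\|_{y\ge2}\lesssim\e D .\qedhere
\]
\end{proof}

\subsection{Virial corrections}

For an admissible weight $a$, define
\[
M_a:=\int g\,(aP-a_\infty\chi Y),\qquad F_a:=\int a\om\,\p_tg .
\]
Integration by parts gives
\begin{equation}\label{F}
F_a=a_\infty Y-\int(\La a)P+\ell\int a\om\phi,\qquad\text{and hence}\qquad|F_a|\lesssim D^{1/2}.
\end{equation}

\begin{lem}\label{l:M}
We have $|M_a|\lesssim\e D^{1/2}$ and
\[
M_a'=\frac{a_\infty}8Y^2-\frac12\int\La\Big(\frac a\om\Big)P^2+\ell\int a\phi P-\frac1{2\la^2}\int(\La a+3\ka a)\phi g^2-a_\infty YF_{\chi/\om}+O(\e D).
\]
\end{lem}

\begin{proof}
Write $aP-a_\infty\chi Y=(a-a_\infty\chi)P+a_\infty\chi(P-Y)$, and note that $|a-a_\infty\chi|\lesssim1/y$. Then
\[
|M_a|\lesssim\|g\|\,\|P/y\|+\|g/r\|_{y\ge1}\|r(P-Y)\|\lesssim\e D^{1/2}.
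\]
When the time derivative falls on $g$, we obtain
\[
\frac12\int\frac a\om\La(P^2)+\ell\int a\phi P-a_\infty YF_{\chi/\om}.
\]
We integrate the first term by parts. The boundary term at infinity is $a_\infty Y^2/8$, and the one at zero vanishes by \eqref{basic}. When the derivative falls on $P$ and $Y$, Lemma \ref{l:eqs} gives
\[
\la^{-2}\int a\phi\,g(\La-\ka)g+O(\e D)=-\frac1{2\la^2}\int(\La a+3\ka a)\phi g^2+O(\e D).
\]
When it falls on the weights, the result is $O\big(|\ell|\,\|g\|(\|P/y\|+|Y|)\big)=O(\e D)$.
\end{proof}

For $a=\mu$, two of these terms cancel the main terms of \eqref{Y'}. We are left with
\begin{equation}\label{first}
(Y+M_\mu)'=\q(P,P)-\mu_\infty YF_{\chi/\om}+O(\e D),
\end{equation}
where
\[
\q(u,v):=\frac{\mu_\infty}8u(\infty)v(\infty)+\int Wuv,\qquad
W:=-\frac12\La\Big(\frac\mu\om\Big)=\begin{cases}y^{-2}+y^{-4}&\text{(YM)},\\ y^{-2}&\text{(WM)}.\end{cases}
\]
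In particular $\q(P,P)\ge D_0$. This does not control the error $O(\e D)$, so we need a second correction.

\begin{lem}\label{l:N}
There are a functional $N$ and a constant $C_1$ such that $|N|\lesssim\e D^{1/2}$ and
\[
N'\ge\frac18D-C_1D_0-YF_{\chi/\om}-C\e D .
\]
For fixed $\la$, the functional $N$ is a bounded bilinear form in $(g,p)$.
\end{lem}

\begin{proof}
Define
\[
\T u(r):=\int_0^r\chi\phi^{-2}u-\int_r^\infty(1-\chi)\phi^{-2}u,\qquad X:=\T P .
\]
Then $\La X=\phi^{-2}P$. Since $\phi(\La-\ka)g=\phi^2\La(g/\phi)$, integration by parts and \eqref{orth} give $\T(\phi(\La-\ka)g)=g/\phi$. Hence
\[
\p_tX=\la^{-2}g/\phi+\T S-\ell\,\widetilde\T P,
\]
where $\widetilde\T$ is defined like $\T$, with the weights $\La(\chi\phi^{-2})$ and $\La((1-\chi)\phi^{-2})$. By \eqref{hardy} with $\alpha=3$,
\begin{equation}\label{Tb}
\|y^3\T u\|_{y\le4}+\|y^3\widetilde\T u\|_{y\le4}\lesssim\|u/y\|_{y\le4}.
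\end{equation}

We choose
\[
a_1:=2\chi-1,\qquad A:=\La a_1+3\ka a_1,\qquad m:=\big(1-\chi(y/2)\big)\frac{\phi}{2y^2}(1+A).
\]
The weight $m$ vanishes for $y\ge4$. Near $y=0$ it satisfies $m=-10+O(y^2)$ and $\La m=O(y^2)$. Set
\[
N_1:=\int m\om\,gX,\qquad N:=M_{a_1}+N_1 .
\]
Since $\om\lesssim y^4$, \eqref{Tb} gives $|N_1|\lesssim\e D_0^{1/2}$. We compute
\[
N_1'=\int mX\La P+\la^{-2}\int my^2g^2+\ell\int m\om\phi X+\int m\om g\,\T S-\ell\int g\big(m\om\widetilde\T P+\La(m\om)X\big).
\]
The first integral equals $-\int m\phi^{-2}P^2-\int(\La m)XP$. By \eqref{Tb} and \eqref{ell}, both $\int(\La m)XP$ and $\ell\int m\om\phi X$ are $O(D_0)$. By \eqref{Tb}, \eqref{gD} and \eqref{Sest},
\[
\Big|\int m\om g\,\T S\Big|\lesssim\|yg/\la\|_{y\le4}\ \la\|S/y\|_{y\le4}\lesssim\e D .
\]
The last term in $N_1'$ is $O(|\ell|\e D_0^{1/2})=O(\e D)$. Adding Lemma \ref{l:M} for $a_1$, in which $\ell\int a_1\phi P=O(D_0)$, we obtain
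\[
N'=\frac18Y^2+\int V_1P^2+\la^{-2}\int V_2g^2-YF_{\chi/\om}+O(D_0)+O(\e D),
\]
where
\[
V_1=-\frac12\La\Big(\frac{a_1}\om\Big)-\frac m{\phi^2},\qquad
V_2=my^2-\frac12A\phi=\frac\phi2\Big(1-\chi(y/2)-\chi(y/2)A\Big).
\]
For $y\ge2$ we have $A=3\ka\le-1$. Hence $V_2\ge\phi/2$ everywhere. As $y\to0$,
\[
V_1=\Big(-\frac12+\frac{10}{16}\Big)y^{-4}+O(y^{-2})=\frac18y^{-4}+O(y^{-2}),
\]
while $V_1=(2+\ka)/(2\om)\ge0$ for $y\ge4$. Hence $V_1\ge\frac18y^{-4}-Cy^{-2}$ everywhere, and the lemma follows.
\end{proof}

\subsection{The logarithmic correction}

It remains to remove terms of the form $YF_a$. Formally $F_a$ is the time derivative of $\int a\om g$, but this integral need not converge for $g\in H$. Following the idea of \cite{Rod}, we truncate it:
\[
I_a(\rho):=\int a\om\,\big(1-\chi(r/\rho)\big)g .
\]
Let $\rho(t)>0$ be $C^1$. Then
\[
\frac d{dt}I_a(\rho)=F_a-\int a\om\chi(r/\rho)(p+\ell\phi)-\ell\int\La(a\om)\big(1-\chi(r/\rho)\big)g+\frac{\rho'}\rho\int a\om(\La\chi)(r/\rho)\,g .
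\]
We have $\int_\rho^\infty|p|\lesssim\e/\rho$ and $|\ell|\int_\rho^\infty\phi\lesssim|\la'|/\rho$. Also $\|\La(a\om)\|\lesssim1$. Therefore
\begin{equation}\label{I'}
\frac d{dt}I_a(\rho)=F_a+O\Big(\e\Big(\frac1\rho+\frac{|\rho'|}\rho+D^{1/2}\Big)\Big).
\end{equation}
The proofs of \eqref{F}, \eqref{I'} and the first two bounds in \eqref{ell} use only the first equation in \eqref{geq}. They therefore apply directly to all finite energy solutions in $\U(\e)$.

Let $h\in C^1(\R)$ satisfy $h(x)=x$ for $|x|\le\sqrt\e$, $|h|\le2\sqrt\e$ and $0\le h'\le1$. Define
\[
K_a:=Y\,h\big(I_a(1/|Y|)\big)\quad\text{if }Y\ne0,\qquad K_a:=0\quad\text{if }Y=0 .
\]

\begin{lem}\label{l:K}
We have $|K_a|\le2\sqrt\e\,|Y|$. The function $K_a$ is locally Lipschitz in time, and almost everywhere
\[
K_a'=YF_a+O(\sqrt\e\,D).
\]
\end{lem}

\begin{proof}
The first bound is clear. Suppose that $Y\ne0$, and put $\rho=1/|Y|$ and $I=I_a(\rho)$. Since $|\rho'|/\rho=|Y'|/|Y|$, \eqref{I'} and \eqref{ell} give $YI'=YF_a+O(\e D)$. Also $|Y'h(I)|\lesssim\sqrt\e D$. Thus
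\[
K_a'=YF_a-(1-h'(I))YF_a+O(\sqrt\e\,D).
\]
The middle term vanishes unless $|I|\ge\sqrt\e$.

To treat that case, split the integral defining $I$ at $r=\e\rho$. Since $\la^2\om^2/\phi=r^2\om\le4r^2$, the Cauchy--Schwarz inequality gives
\[
|I|\lesssim\Big(\la^{-2}\int\phi g^2\Big)^{1/2}\Big(\int_0^{\e\rho}r^2\Big)^{1/2}+\int_{\e\rho}^{2\rho}|g|\lesssim\frac{\e D^{1/2}}{|Y|}+\e|\log\e| .
\]
So $|I|\ge\sqrt\e$ forces $|Y|\lesssim\sqrt\e D^{1/2}$. Then $|YF_a|\lesssim\sqrt\e D$ by \eqref{F}. This proves the formula on $\{Y\neq0\}$.

The function $K_a$ is continuous, vanishes on $\{Y=0\}$, and has locally uniformly bounded derivative on the complement. It is therefore locally Lipschitz. Almost everywhere on $\{Y=0\}$ we have $K_a'=0=YF_a$.
\end{proof}

\subsection{The Riccati inequality}

Set $\beta:=\int\om\phi=\int_0^\infty(\La Q)^2\,r\,dr$.

\begin{prop}[Monotonicity]\label{p:main}
There exist $\e_1,C>0$ with the following property. Let $0<\e\le\e_1$ and $\de:=\e^{1/4}$. There is a continuous function $Z:\U(\e)\to\R$, which vanishes when $p=0$, such that
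\begin{equation}\label{ZY}
|Z-Y|\le C\big(\de^2|Y|+\e D^{1/2}\big).
\end{equation}
Along every finite energy solution in $\U(\e)$, and for all $t_1<t_2$ in its interval of existence,
\begin{equation}\label{ric}
Z(t_2)-Z(t_1)\ge\int_{t_1}^{t_2}\Big(\frac{1-C\de}\beta Z^2+\frac\de{20}D\Big)dt .
\end{equation}
\end{prop}

\begin{proof}
We first extract a multiple of $Y^2$ from $\q(P,P)$. Let $\Pi(y):=\beta^{-1}\int_0^y\om\phi$, so that $\Pi=O(y^6)$ near zero and $\Pi(\infty)=1$. Integrating by parts and using \eqref{ids}, we find
\[
\q(\Pi,\Pi)=\int\frac\mu\om\Pi\La\Pi=\frac1\beta\int\mu\phi\,\Pi=-\frac1\beta\int\Pi\,\La(2+\ka)=\frac1{\beta^2}\int(2+\ka)\om\phi=\frac1\beta .
\]
The last step holds because $2(1+\ka)\om\phi=\La(\om\phi)$ has integral zero.

The weight $a_2(y):=\mu_\infty/8+\int_y^\infty W\Pi$ is admissible, and $\int a_2\om\phi=\beta\,\q(\Pi,\Pi)=1$. Applying \eqref{F} to $a_2$ and to the constant weight $1$, we get
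\begin{equation}\label{F1}
F_{a_2}=\q(\Pi,P)+\ell,\qquad F_1=Y+\beta\ell .
\end{equation}
Since $\q(P-Y\Pi,P-Y\Pi)\ge0$, it follows that
\begin{equation}\label{sharp}
\q(P,P)\ge2Y\q(\Pi,P)-\frac{Y^2}\beta=\frac{Y^2}\beta+YF_{a_3},\qquad a_3:=2a_2-\frac2\beta .
\end{equation}

Now define
\[
Z:=Y+M_\mu+\de N+K_{a_4},\qquad a_4:=(\mu_\infty+\de)\frac\chi\om-(1-C_1\de)a_3 .
\]
The weight $a_4$ is admissible, uniformly in $\de$. The bound \eqref{ZY} follows from Lemmas \ref{l:M}, \ref{l:N} and \ref{l:K}, and $Z=0$ when $p=0$. By \eqref{first}, Lemma \ref{l:N} and the inequality $D_0\le\q(P,P)$,
\[
(Y+M_\mu+\de N)'\ge(1-C_1\de)\q(P,P)+\frac\de8D-(\mu_\infty+\de)YF_{\chi/\om}-C\e D .
\]
We insert \eqref{sharp} and add Lemma \ref{l:K}. All terms of the form $YF_a$ cancel, and we obtain
\[
Z'\ge\frac{1-C_1\de}\beta Y^2+\Big(\frac\de8-C\de^2\Big)D\qquad\text{a.e.}
\]
By \eqref{ZY} we have $Z^2\le(1+C\de)Y^2+C\de^{-1}\e^2D$. This proves \eqref{ric} for smooth solutions, if $\e_1$ is small.

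It remains to remove the smoothness assumption. The map $\vec\psi\mapsto(\la,g(\la\cdot),\la p(\la\cdot))$ is continuous on $\U(\e)$. In these variables $\la Y$ is a bounded linear form, and $\la M_\mu$, $\la N$, $\la^2D$ are bounded quadratic forms. The function $K_{a_4}$ is continuous where $Y\ne0$, and is bounded by $2\sqrt\e|Y|$. Hence $Z$ and $D$ are continuous on $\U(\e)$. By Proposition \ref{p:cauchy}(i) and (iii), the inequality \eqref{ric} passes to all finite energy solutions.
\end{proof}

\section{Dynamics of one-bubble solutions}

\subsection{Consequences of the monotonicity}

We decrease $\e_1$ when needed, and set $\e_0:=\e_1/2$.

\begin{lem}\label{l:cons}
Let $\e\le\e_1$, and let $\vec\psi(t)\in\U(\e)$ be a solution. With the convention $1/\infty=0$,
\begin{equation}\label{apriori}
-\frac{(1+C\de)\beta}{t-T_-}\le Z(t)\le\frac{(1+C\de)\beta}{T_+-t},\qquad
\de\int_{t_1}^{t_2}D\,dt\lesssim\frac1{T_+-t_2}+\frac1{t_1-T_-}.
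\end{equation}
If $T_+<\infty$, then $\la(t)\lesssim\e(T_+-t)$, and $Z(t)\to\infty$ as $t\to T_+$.
\end{lem}

\begin{proof}
Let $c=(1-C\de)/\beta$ and suppose that $Z(t_1)>0$. For $t\geq t_1$, the function $z(t)=Z(t_1)+c\int_{t_1}^tZ^2\,dt$ satisfies $0<z\le Z$. Thus $z'\ge cz^2$, and $T_+-t_1\le1/(cZ(t_1))$. This gives the upper bound for $Z$. The lower bound is proved in the same way in backward time. The bound for $D$ then follows from \eqref{ric}.

Let $T_+<\infty$. If $\la$ were bounded below, we would have $\E(\vec\psi(t);T_+-t)\lesssim\e^2+o(1)$, contrary to \eqref{conc}. Since $|\la'|\lesssim\e$, we conclude that $\la(t)\lesssim\e(T_+-t)$. If the nondecreasing function $Z$ were bounded, then $D$ would be integrable on $[0,T_+)$, and so would $|\ell|\lesssim D^{1/2}$. Then $\la$ would be bounded below, which we have just excluded.
\end{proof}

\subsection{Proof of Theorem \ref{t:2}}

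In parts (a) and (b) we use the functional $Z$ with $\e=\e_0$.

(a) Since $\E(\vec\psi)>\E(\vec Q)$, we have $D(t)>0$ for all $t$. Hence $Z$ is strictly increasing. By \eqref{apriori}, a positive value of $Z$ forces $T_+<\infty$, and a negative value forces $T_->-\infty$. At least one of these occurs. If $\psi_1=0$, then $Z(0)=0$ and both occur.

(b) Let $\vec\psi^n(0)\to\vec\psi(0)$. Proposition \ref{p:cauchy}(i) gives $\liminf T_+(\vec\psi^n)\ge T_+(\vec\psi)$. This settles the case $T_+(\vec\psi)=\infty$. Otherwise, take $t<T_+(\vec\psi)$ with $Z(\vec\psi(t))>0$. By the continuity of $Z$ and \eqref{apriori},
\[
\limsup_{n\to\infty}T_+(\vec\psi^n)\le t+\frac{2\beta}{Z(\vec\psi(t))}.
\]
By Lemma \ref{l:cons}, the right side tends to $T_+(\vec\psi)$ as $t\to T_+(\vec\psi)$.

(c) Take $\e^2=2(\E(\vec\psi)-\E(\vec Q))$. We have $Y(0)=b/\la$. By \eqref{ZY} and \eqref{basic},
\[
Z(0)\ge\frac b{2\la}-\frac{C\e^2}\la\ge\frac b{4\la}
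\]
if $C_0$ is large. Now \eqref{apriori} gives $T_+\le8\beta\la/b$. \qed

\subsection{The rate of concentration}

\begin{lem}\label{l:rate}
Let $\e\le\e_1$, and let $\vec\psi(t)\in\U(\e)$ be a solution with $T:=T_+<\infty$. Then, for $t$ close to $T$,
\[
1\le\frac{\log\la(t)}{\log(T-t)}\le1+C\e^{1/4}.
\]
\end{lem}

\begin{proof}
The lower bound holds because $\la(t)\le T-t$. Choose $t_0$ with $T-t_0<1$ and $Z(t_0)>0$. Below, $O(1)$ denotes quantities that are bounded as $t\to T$.

By \eqref{ric} and \eqref{apriori}, we have $\de\int_{T-2\sigma}^{T-\sigma}D\,dt\lesssim1/\sigma$ whenever $T-2\sigma\geq t_0$. Applying the Cauchy--Schwarz inequality on these intervals and summing dyadically gives
\[
\int_{t_0}^tD^{1/2}\,dt\le C\de^{-1/2}|\log(T-t)|+O(1).
\]
By \eqref{ZY} and \eqref{apriori}, we have $Y\le(1+C\de)\beta/(T-t)+C\e D^{1/2}$. Combining this with \eqref{F1}, and with \eqref{I'} for $\rho=T-t$, we get
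\[
-\beta\ell=Y-F_1\le\frac{(1+C\de)\beta}{T-t}-\frac d{dt}I_1(T-t)+C\e D^{1/2}.
\]
Moreover,
\[
|I_1(T-t)|\lesssim\e\int_0^{2(T-t)}\om\lesssim\e(1+|\log\la(t)|).
\]
Integrating from $t_0$ to $t$, we obtain $(1-C\e)|\log\la(t)|\le(1+C\de)|\log(T-t)|+O(1)$, which proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{t:1}}

We reduce to the case of small excess energy by a cutoff. We say that $\vec\psi\in\HH$ is \emph{$(\eta,\tau)$-close to $Q_\nu$} if $\|\vec\psi-\vec Q_\nu\|_{\HH(r\le8\tau)}\le\eta$. Its \emph{truncation} is then
\[
\vec Q_\nu+\big(1-\chi(r/4\tau)\big)(\vec\psi-\vec Q_\nu)\in\HH_Q .
\]

\begin{lem}\label{l:loc}
There is $\eta_0>0$ with the following property. Let $\vec\psi(t)$ be a solution such that $\vec\psi(t_0)$ is $(\eta,\tau)$-close to $Q_\nu$, with $\eta\le\eta_0$. Let $\vec\psi^\flat(t)$ be the solution whose value at $t_0$ is the truncation of $\vec\psi(t_0)$. Then:
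\begin{enumerate}
\item[(i)] $\vec\psi^\flat\in\U(C\eta)\subset\U(\e_0)$, and its modulation parameter at $t_0$ is comparable to $\nu$;
\item[(ii)] the two maximal intervals of existence have the same intersection with $(t_0-4\tau,t_0+4\tau)$, and there $\psi=\psi^\flat$ for $r\le4\tau-|t-t_0|$;
\item[(iii)] if $T_+(\vec\psi)<t_0+4\tau$, then $\vec\psi$ blows up with one bubble.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\|\vec\psi^\flat(t_0)-\vec Q_\nu\|_\HH\lesssim\eta$. So (i) follows from \eqref{bog} and Lemma \ref{l:mod}. The solutions agree in the cone while both exist, by Proposition \ref{p:cauchy}(ii). If one of them blows up at a time $T$ with $|T-t_0|<4\tau$, it concentrates energy at $(T,0)$ by \eqref{conc}. The other one therefore cannot be continuous in $\HH$ up to $T$. This proves (ii). Part (iii) follows from (ii), \eqref{conc} and $\E(\vec\psi^\flat)<2\E(\vec Q)$.
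\end{proof}

Let $\vec\psi(0)\in\B$ and $T=T_+(\vec\psi)$. We apply Theorem \ref{t:JK}, in which $J=1$. After a symmetry we may assume that $Q^1=Q$. Put $\tau_n=T-t_n$. The norm of $\vec\psi^*-(\psi^*(0),0)$ on $\{r\le8\tau_n\}$ tends to zero. Hence $\vec\psi(t_n)$ is $(\eta_n,\tau_n)$-close to $Q_{\la_{n,1}}$, with $\eta_n\to0$. For large $n$, the corresponding truncated solution lies in $\U(C\eta_n)$ and blows up at time $T$, by Lemma \ref{l:loc}.

Fix $n$ with $\eta_n\le\eta_0/2$, and consider data converging to $\vec\psi(0)$. Their solutions converge to $\vec\psi(t_n)$ at time $t_n$. They are thus eventually $(\eta_0,\tau_n)$-close to $Q_{\la_{n,1}}$ at that time, and their truncations converge to the truncation of $\vec\psi(t_n)$. By Theorem \ref{t:2}(b), the blow-up times of the truncated solutions converge to $T<t_n+4\tau_n$. By Lemma \ref{l:loc}, the original solutions eventually blow up at those same times, with one bubble. So $\B$ is open and $T_+$ is continuous on $\B$.

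Finally, fix any large $n$, and let $\la(t)$ be the modulation parameter of the $n$-th truncated solution. For $t\in[t_n,T)$ and $r\le T-t$ we have $|\psi-Q_{\la(t)}|\lesssim\eta_n$. Also $\la(t)\lesssim\eta_n(T-t)$. Hence $\la(t)/2\le\la_*(t)\le2\la(t)$. By Lemma \ref{l:rate}, all limit points of $\log\la_*(t)/\log(T-t)$ as $t\to T$ lie in $[1,1+C\eta_n^{1/4}]$. Letting $n\to\infty$ finishes the proof. \qed

\section{Construction of a dense set of blow-up solutions}

\subsection{A local bound and an incoming pulse}

We first localize \eqref{apriori}.

\begin{lem}\label{l:local}
Let $\vec\psi(t)$ be a solution defined on $[t_0-\tau,t_0+2\tau]$, and suppose that $\vec\psi(t_0)$ is $(\eta_0,\tau)$-close to $Q_\nu$. Then, for $\nu\le s\le\tau$,
\[
\int_{t_0}^{t_0+\tau}\!\!\int_s^{2\tau}\frac{(\psi-Q(\infty))^2}{r^3}\,dr\,dt\le C_2\Big(\frac1\tau+\frac{\tau\nu^4}{s^6}\Big),
\]
where $C_2$ is an absolute constant.
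\end{lem}

\begin{proof}
By Lemma \ref{l:loc}, we may replace $\vec\psi$ by $\vec\psi^\flat\in\U(\e_0)$. Then \eqref{apriori} gives $\int_{t_0}^{t_0+\tau}D\,dt\lesssim1/\tau$. It follows that $\int_{t_0}^{t_0+\tau}|\ell|\,dt\lesssim1$, so $\la(t)$ is comparable to $\nu$ on this interval. For $r\ge\nu$ we therefore have $r^{-2}\lesssim\la^{-2}\phi$ and $|Q_\la-Q(\infty)|\lesssim\nu^2/r^2$. The bound follows by writing $\psi-Q(\infty)=g+(Q_\la-Q(\infty))$.
\end{proof}

Fix $\theta\in C_c^\infty(0,1)$ with $0\le\theta\le1$ and $\theta=1$ on $[\frac14,\frac34]$.

\begin{lem}\label{l:pulse}
Let $\vec\psi(t)$ be a solution defined on $[0,t_*]$. There is $C_3\ge1$, depending only on $\E(\vec\psi)$, such that the following holds. Let $0<\alpha\le1$ and $0<C_3s\le\tau\le t_*$. Set $u_0(v):=\alpha\sqrt s\,\theta(v/s)$, and let $\vec\psi^\sharp$ be the solution with data
\[
\vec\psi^\sharp(0)=\vec\psi(0)+r^{-1/2}\big(u_0(r-t_*),\,u_0'(r-t_*)\big).
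\]
Then $\vec\psi^\sharp$ is defined on $[0,t_*)$, and
\begin{gather}
\|\vec\psi^\sharp(0)-\vec\psi(0)\|_\HH+\|\vec\psi^\sharp(t_*-\tau)-\vec\psi(t_*-\tau)\|_{\HH(r\le8\tau)}\le C_3\alpha,\label{up}\\
\int_{t_*-\tau}^{t_*}\int_s^{2\tau}\frac{(\psi^\sharp-\psi)^2}{r^3}\,dr\,dt\ge\frac{\alpha^2}{C_3s}.\label{low}
\end{gather}
\end{lem}

\begin{proof}
The bound at $t=0$ holds because $\int\big((u_0')^2+t_*^{-2}u_0^2\big)dv\lesssim\alpha^2$. The two solutions agree for $r+t\le t_*$. By \eqref{conc}, $\vec\psi^\sharp$ cannot blow up before $t_*$.

Let $u:=\sqrt r(\psi^\sharp-\psi)$, extended by zero to $r\le0$. On $[0,t_*)\times\R$ it solves
\[
\p_t^2u-\p_r^2u=-Vu,\qquad|V|\le L/r^2 .
\]
Here $L\geq1$ depends only on $\E(\vec\psi)$. Indeed, $f'$ is bounded for (WM), and the energy controls the $L^\infty$ norm for (YM).

Set $v:=r+t-t_*$ and $\sigma:=t_*-t$. Then $u$ is supported in $\{v\ge0\}$, where $r=\sigma+v\ge\sigma$. The free wave with the same data is $u_0(v)$. Fix $t$, and let $U(v')$ be the supremum of $|u|$ on the line $\{v=v'\}$ over the times $[0,t]$. We apply d'Alembert's formula and integrate in the variables $(t',v')$. Since $\int_0^t(t_*-t')^{-2}dt'\le1/\sigma$, at all times in $[0,t]$ we have
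\[
|u-u_0(v)|\le\frac L\sigma\int_0^vU(v')\,dv' .
\]
Gronwall's inequality gives
\begin{equation}\label{gron}
U(v)\le\alpha\sqrt s\,e^{Lv/\sigma},\qquad|u-u_0(v)|\le\alpha\sqrt s\,\big(e^{Lv/\sigma}-1\big).
\end{equation}
Next we integrate the equation along characteristics. The backward characteristic with $r-t$ constant spends time at most $v/2$ in the support of $u$. Thus
\[
|(\p_t+\p_r)u-2u_0'(v)|\le\frac L\sigma\,\alpha\sqrt s\,e^{Lv/\sigma},\qquad
|(\p_t-\p_r)u|\le\frac{Lv}{\sigma^2}\,\alpha\sqrt s\,e^{Lv/\sigma}.
\]
For $\sigma=\tau$ and $0\leq v\le7\tau$, these bounds give
\[
|\p_tu|+|\p_ru|+|u|/r\lesssim_L|u_0'(v)|+\alpha\sqrt s/\tau .
\]
Squaring and integrating in $r$ proves \eqref{up}.

For \eqref{low}, consider the region $3Ls\le\sigma\le6Ls$, $s/4\le v\le3s/4$. If $C_3\geq6L$, it lies in the domain of integration. In this region $r\le7Ls$, and $|u|\ge\alpha\sqrt s/2$ by \eqref{gron}. The integrand $u^2r^{-4}$ is therefore at least $c_L\alpha^2s^{-3}$, and the region has area $3Ls^2/2$. This proves \eqref{low}.
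\end{proof}

\subsection{Proof of Theorem \ref{t:3}}

Let $\vec\psi(t)$ be a solution which does not scatter. By Proposition \ref{p:cauchy}(iv), we have $J\ge1$ in Theorem \ref{t:JK}. After a symmetry, $Q^1=Q$. Set
\[
\nu_n:=\la_{n,1},\qquad\tau_n:=(\la_{n,1}\la_{n,2})^{1/2},
\]
so that $\nu_n\ll\tau_n\ll\la_{n,2}$. On $\{r\le8\tau_n\}$, the outer bubbles and $\vec\psi_n^*$ converge to constants in the $\HH$ norm. Hence, for large $n$, the pair $\vec\psi(t_n)$ is $(\eta_0/2,\tau_n)$-close to $Q_{\nu_n}$. Also $[t_n-\tau_n,t_n+2\tau_n]\subset[0,T_+)$ for large $n$.

Take any $\alpha>0$ with $C_3\alpha\le\eta_0/2$. Choose $\vartheta\in(0,1/C_3)$ so small that $\alpha^2/(C_3\vartheta)>8C_2$. Then fix $n$ so large that, in addition, $(\nu_n/\tau_n)^4\le\vartheta^6$. Let $\vec\psi^\sharp$ be given by Lemma \ref{l:pulse} with
\[
\tau=\tau_n,\qquad t_*=t_n+\tau_n,\qquad s=\vartheta\tau_n .
\]
Note that $\nu_n\le s$. By \eqref{up}, the pair $\vec\psi^\sharp(t_n)$ is $(\eta_0,\tau_n)$-close to $Q_{\nu_n}$.

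Suppose that $T_+(\vec\psi^\sharp)>t_n+2\tau_n$. Then Lemma \ref{l:local} applies to both $\psi$ and $\psi^\sharp$, with right side at most $2C_2/\tau_n$. Combining this with \eqref{low}, we get
\[
\frac{\alpha^2}{C_3\vartheta\tau_n}\le\int_{t_n}^{t_n+\tau_n}\!\!\int_s^{2\tau_n}\frac{(\psi^\sharp-\psi)^2}{r^3}\,dr\,dt\le\frac{8C_2}{\tau_n},
\]
contrary to the choice of $\vartheta$. Thus $T_+(\vec\psi^\sharp)\le t_n+2\tau_n$, and $\vec\psi^\sharp(0)\in\B$ by Lemma \ref{l:loc}(iii). The perturbation $\vec\psi^\sharp(0)-\vec\psi(0)$ is smooth and compactly supported in $(0,\infty)$. Its norm is at most $C_3\alpha$, which can be made arbitrarily small. This proves the first assertion.

The union of $\B$ with the set of scattering data is therefore dense. It is open by Theorem \ref{t:1} and Proposition \ref{p:cauchy}(iv). If $i\ne j$, no solution in $\HH_{i,j}$ scatters, so $\B\cap\HH_{i,j}$ is open and dense in $\HH_{i,j}$. The same is true of its image under $(\psi_0,\psi_1)\mapsto(\psi_0,-\psi_1)$, and hence of the intersection of these two sets. \qed

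\begin{thebibliography}{99}

\bibitem{BOS} P. Bizo\'n, Yu. N. Ovchinnikov and I. M. Sigal, \emph{Collapse of an instanton}, Nonlinearity 17 (2004), 1179--1191.

\bibitem{Cote} R. C\^ote, \emph{Instability of nonconstant harmonic maps for the $(1+2)$-dimensional equivariant wave map system}, Int. Math. Res. Not. (2005), 3525--3549.

\bibitem{CKM} R. C\^ote, C. Kenig and F. Merle, \emph{Scattering below critical energy for the radial 4D Yang--Mills equation and for the 2D corotational wave map system}, Comm. Math. Phys. 284 (2008), 203--225.

\bibitem{J} J. Jendrej, \emph{Construction of two-bubble solutions for energy-critical wave equations}, Amer. J. Math. 141 (2019), 55--118.

\bibitem{JKr} J. Jendrej and J. Krieger, \emph{Concentric bubbles concentrating in finite time for the energy critical wave maps equation}, preprint, 2025.

\bibitem{JL1} J. Jendrej and A. Lawrie, \emph{Two-bubble dynamics for threshold solutions to the wave maps equation}, Invent. Math. 213 (2018), 1249--1325.

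\bibitem{JL2} J. Jendrej and A. Lawrie, \emph{Soliton resolution for energy-critical wave maps in the equivariant case}, J. Amer. Math. Soc. 38 (2025).

\bibitem{JYZ} J. Jendrej, Y. Yin and L. Zhao, \emph{Nonexistence of blow-up solutions with smooth radiation for energy-critical equivariant wave maps}, arXiv:2607.04952.

\bibitem{JiaK} H. Jia and C. Kenig, \emph{Asymptotic decomposition for semilinear wave and equivariant wave map equations}, Amer. J. Math. 139 (2017), 1521--1603; arXiv:1503.06715.

\bibitem{KMS} J. Krieger, S. Miao and W. Schlag, \emph{A stability theory beyond the co-rotational setting for critical wave maps blow up}, arXiv:2009.08843.

\bibitem{KP} J. Krieger and J. M. Palacios, \emph{Long finite time bubble trees for two co-rotational wave maps}, arXiv:2602.22825.

\bibitem{KST1} J. Krieger, W. Schlag and D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. 171 (2008), 543--615.

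\bibitem{KST2} J. Krieger, W. Schlag and D. Tataru, \emph{Renormalization and blow up for the critical Yang--Mills problem}, Adv. Math. 221 (2009), 1445--1521.

\bibitem{MR} F. Merle and P. Rapha\"el, \emph{The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schr\"odinger equation}, Ann. of Math. 161 (2005), 157--222.

\bibitem{Ra} P. Rapha\"el, \emph{Stability of the log-log bound for blow up solutions to the critical non linear Schr\"odinger equation}, Math. Ann. 331 (2005), 577--609.

\bibitem{RR} P. Rapha\"el and I. Rodnianski, \emph{Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}, Publ. Math. Inst. Hautes \'Etudes Sci. 115 (2012), 1--122.

\bibitem{RSz} P. Rapha\"el and J. Szeftel, \emph{Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS}, J. Amer. Math. Soc. 24 (2011), 471--546.

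\bibitem{RS} I. Rodnianski and J. Sterbenz, \emph{On the formation of singularities in the critical $O(3)$ $\sigma$-model}, Ann. of Math. 172 (2010), 187--242.

\bibitem{Rod} C. Rodriguez, \emph{Threshold dynamics for corotational wave maps}, Anal. PDE 14 (2021).

\bibitem{STZ} J. Shatah and A. S. Tahvildar-Zadeh, \emph{On the Cauchy problem for equivariant wave maps}, Comm. Pure Appl. Math. 47 (1994), 719--754.

\bibitem{Str} M. Struwe, \emph{Equivariant wave maps in two space dimensions}, Comm. Pure Appl. Math. 56 (2003), 815--823.

\end{thebibliography}

\end{document}
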